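\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sle}{\preccurlyeq}
\newcommand{\sge}{\succcurlyeq}

\title{Lifting Heavy Tails:\\Agnostic Learning Beyond Polynomial Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

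\begin{abstract}
Polynomial regression agnostically learns halfspaces when the examples have sub-exponential tails and do not concentrate near hyperplanes. Bun and Steinke (2014) showed that the approximations behind this algorithm cease to exist once the tails are slightly heavier, and asked whether some other choice of features could succeed. We answer their question positively for a broad class of heavy-tailed distributions with dependent coordinates.

We show that halfspaces, and arbitrary functions of a fixed number of halfspaces, can be learned to error $\opt+\eps$ in polynomial time, for every fixed $\eps$, under every image of a Gaussian by a polynomial map of fixed degree. The map is unknown and is subject to no other condition. The same holds under every anti-concentrated distribution that is generated from Gaussian noise or random bits by a map whose Jacobian is bounded in mean square. Such a distribution need not have any moment beyond the second. Examples include correlated log-normal, power-law and stretched-exponential vectors.

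The algorithm never recovers the generating map. It solves a semidefinite program that replaces each example by a polynomial in the unknown normal vector of the halfspace. These polynomials stay close to the original linear forms, but have light tails in every direction. We prove that the program is feasible by constructing such a replacement, with a sum-of-squares certificate, for every Gaussian chaos.
\end{abstract}

\section{Introduction}

Polynomial approximation is the main source of algorithms for learning with adversarial label noise. If every concept in a class is close in $L_1$ to a low-degree polynomial, then regression over such polynomials learns the class \cite{KKMS08}. Whether the approximations exist depends on the tails of the input distribution, and classical approximation theory places the boundary at roughly exponential decay.

Many ordinary distributions lie beyond this boundary. A product of three Gaussians does, as do log-normal and power-law variables. For them the failure is complete: raising the degree does not drive the error to zero \cite{BS14}.

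In this work, we show that this boundary is not a computational one. We give a single algorithm for a large family of distributions on the far side of it. The algorithm rests on a structural result, which says that heavy tails of a common kind can be removed by passing to a space of polynomially larger dimension.

\subsection{Agnostic Learning under Heavy Tails}

In the agnostic model \cite{KSS94}, the learner receives independent samples from a distribution $\D$ on $\R^n\times\{\pm1\}$. Nothing is assumed about the labels. We consider the class $\C_k$ of functions of $k$ halfspaces,
\[
f(x)=B\bigl(\sgn(\ip{w_1}{x}-\theta_1),\dots,\sgn(\ip{w_k}{x}-\theta_k)\bigr),
\]
where the $w_j$ are unit vectors and $B:\{\pm1\}^k\to\{\pm1\}$ is arbitrary. Write $\opt=\inf_{f\in\C_k}\P[f(x)\ne y]$. The goal is a hypothesis with error at most $\opt+\eps$. Following \cite{KKMS08,BS14}, we call an algorithm efficient if it runs in time polynomial in $n$ when $\eps$ and the other parameters are fixed.\footnote{Throughout, $n\ge2$ and $\eps\le1/2$. Our learners succeed with probability $1-\delta$, at the cost of a factor $\mathrm{polylog}(1/\delta)$ that we omit from running times.}

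Under standard hardness assumptions, no such algorithm exists for arbitrary marginals, even when $k=1$ \cite{Dan16,Tie23}. Efficient algorithms are known for log-concave marginals \cite{KKMS08,KKM13}. Bun and Steinke \cite{BS14} proved that if a density on the line is at least $C\exp(-|x|^\alpha)$ for some $\alpha<1$, then the sign function is at positive $L_1$ distance from the set of all polynomials. They extended this to product distributions with one such coordinate, and they raised the following problem.

\begin{question}\label{q:main}
Can halfspaces be agnostically learned under heavy-tailed distributions, perhaps by regression over features other than monomials?
\end{question}

A positive answer needs some structural hypothesis, since any hard distribution can be mixed with a small amount of a heavy-tailed one.

\subsubsection{Our Results}

Our hypothesis is that the data are generated from simple noise by a map that is not too sensitive. The learner sees neither the map nor the noise. The cleanest case is a polynomial map. Throughout, $G$ denotes a standard Gaussian vector in $\R^m$, where $m$ is arbitrary.

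\begin{theorem}\label{thm:poly}
There is an algorithm that learns $\C_k$ to error $\opt+\eps$ whenever the marginal of $\D$ is the law of $P(G)$ for some polynomial map $P:\R^m\to\R^n$ of degree at most $d$. It runs in time $n^{C}$, where $C=(2k/\eps)^{2^{O(d)}}$.
\end{theorem}

The map $P$ need not be generic, invertible or well conditioned. The case $d=3$ already lies beyond polynomial approximation. Indeed, the density of $G_1^3$ is at least $C\exp(-|x|^{2/3})$, so the impossibility result of \cite{BS14} applies to every rotation of $(G_1^3,G_2,\dots,G_n)$. The class of distributions in Theorem~\ref{thm:poly} is closed under polynomial maps. Hence the theorem also learns functions of $k$ polynomial threshold functions of any fixed degree.

The degree of the map can be replaced by a bound on its average sensitivity.

\begin{definition}\label{def:generated}
A distribution on $\R^n$ is \emph{$L$-generated} if it is the law of $F(G)$, where the coordinates of $F:\R^m\to\R^n$ and their weak gradients are square-integrable under the Gaussian measure, and
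\[
\E\,\bigl|\nabla\ip{w}{F}(G)\bigr|^2\le L^2\qquad\text{for every unit vector }w.
\]
We also allow $G$ to be replaced by a uniform point of $\{\pm1\}^m$ and $\nabla$ by the discrete gradient.
\end{definition}

If $J$ is the Jacobian of $F$, the condition reads $\E[JJ^{\mathsf T}]\preceq L^2I$. A worst-case bound on $J$ would force sub-Gaussian tails. The mean-square bound gives finite variance, and it implies no higher moment.

Say that $f\in\C_k$ makes a \emph{$\gamma$-mistake} on $(x,y)$ if $f(x)\ne y$ or $|\ip{w_j}{x}-\theta_j|\le\gamma$ for some $j$. Let $\opt_\gamma$ be the infimum over $\C_k$ of the probability of a $\gamma$-mistake.

\begin{theorem}\label{thm:general}
There is an algorithm that, given $L\ge\gamma>0$, learns $\C_k$ to error $\opt_\gamma+\eps$ whenever the marginal of $\D$ is $L$-generated. It runs in time $n^C$, where $C=\exp\exp O\bigl((kL/\gamma\eps)^2\bigr)$.

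In particular, if every slab of width $2\gamma$ has probability at most $\eps/k$, the error is at most $\opt+2\eps$.
\end{theorem}

The margin $\gamma$ is compared with $L$, which bounds the standard deviation of a linear form. It is not compared with the length of an example, which may be $L\sqrt n$. So the condition on slabs is the usual anti-concentration assumption. Here is a concrete family that satisfies it.

\begin{corollary}\label{cor:copula}
Fix $\kappa\ge1$ and a $C^1$ function $\varphi$ with $\varphi'>0$ such that $\varphi(G_1)$ and $\varphi'(G_1)$ are square-integrable. Suppose the marginal is the law of $U(\varphi(Y_1),\dots,\varphi(Y_n))$, where $U$ is an unknown orthogonal matrix and $Y$ is a centered Gaussian vector with unit variances and unknown covariance between $I/\kappa$ and $\kappa I$. Then $\C_k$ can be learned to error $\opt+\eps$ in time $n^{C(\varphi,\kappa,k,\eps)}$.
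\end{corollary}

The law of $\varphi(Y_i)$ may be log-normal, Student's $t$ with more than two degrees of freedom, or have density proportional to $\exp(-|x|^\alpha)$ for any $\alpha\in(0,1)$. These are the three kinds of tails singled out in \cite{BS14}.

Our exponents are large, and our hypotheses are not themselves halfspaces. We also do not settle Question~\ref{q:main} for every anti-concentrated distribution of finite variance. Section~\ref{sec:further} returns to these points.

\subsubsection{Related Work}

Polynomial regression was analyzed for log-concave marginals by Kalai et al.~\cite{KKMS08}, and for functions of halfspaces by Kane, Klivans and Meka \cite{KKM13}. Chandrasekaran et al.~\cite{CKK+24} treated strictly sub-exponential marginals in a smoothed model. Koehler and Wu \cite{KW25} developed quantitative polynomial approximation under Carleman's condition, which is close to the limit set by \cite{BS14}. Diakonikolas, Kane and Ma \cite{DKM26} recently obtained faster algorithms with error $(1+c)\opt+\eps$ under log-concave marginals. None of these results covers the tails considered here.

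Features other than monomials have been used when the distribution has a known symmetry or product structure. Blais, O'Donnell and Wimmer \cite{BOW10} learn halfspaces under arbitrary product distributions, heavy-tailed or not, using functions of a few coordinates. Wimmer \cite{Wim10} and Feldman and Kothari \cite{FK14} treat permutation-invariant distributions. These methods need access to the independent or exchangeable coordinates. In our setting the independent coordinates are latent, and they may be impossible to recover from the data. To our knowledge, Theorem~\ref{thm:poly} was not known for $d=3$ and $k=1$.

One might try to learn the generating map first. Chen, Li, Li and Zhang \cite{CLLZ22} do so for certain smoothed polynomial maps, while Chen, Li and Li \cite{CLL22} prove statistical query lower bounds for learning very simple neural generators. We avoid this task altogether.

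\subsection{Light-Tailed Lifts}

A natural response to heavy tails is to discard or shrink the extreme examples. In high dimension this may achieve nothing. Every sample of $G\otimes G\otimes G$ is extreme in some directions and ordinary in most others. The correction has to depend on the direction $w$, and the learner does not know which direction matters.

\subsubsection{Our Results}

We regard an example $x$ as the linear function $w\mapsto\ip{w}{x}$ on the unit sphere, and replace it by a polynomial $\ell(w)$ of higher degree. We call $\ell$ a \emph{lift} of $x$. Its coefficients are the new features.

\begin{theorem}[Informal version of Theorem~\ref{thm:lift}]\label{thm:informal}
Let $X$ be a centered Gaussian polynomial vector of degree $d$ with covariance at most $I$. For each $\eta>0$ there is $T=T(d,\eta)$ with the following property. For every power of two $p\ge4$ there is a random polynomial $\ell$ such that, for all unit $w$,
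\[
\E\,(\ell(w)-\ip{w}{X})^2\le\eta^2\qquad\text{and}\qquad\E\,\ell(w)^p\le T^p .
\]
The degree of $\ell$ depends only on $d$ and $p$, and both inequalities have sum-of-squares proofs of such a degree.
\end{theorem}

The essential point is that $T$ does not depend on $p$. The $p$-th norm of $\ip{w}{X}$ can grow like $p^{d/2}$, but $\ell(w)$ behaves like a bounded variable up to any prescribed moment. Ordinary polynomial approximation therefore works on the lift. The two inequalities are convex in $\ell$, so a semidefinite program can search for lifts of the sample without knowing how the sample was made.

To construct the lift, we write $\ip{w}{X}$ in terms of multilinear forms in independent Gaussians and substitute those Gaussians one at a time. One substitution turns a bounded tensor into a sub-Gaussian one. Sub-Gaussian tails are on the good side of the boundary, so a polynomial can truncate the tensor and make it bounded again. The tails never get the chance to compound.

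Several ingredients are borrowed. Decoupling and conditioning on one Gaussian at a time are standard in the study of chaos \cite{dlPG99,Lat06}. Controlling a Gaussian polynomial through auxiliary polynomials of lower degree is also central to Kane's proof that bounded independence fools polynomial threshold functions \cite{Kan11}; see also \cite{STW24}. Sum-of-squares certificates for moments appear in \cite{BBH+12,HL18,KS17}, and are now known for all sub-Gaussian and all log-concave distributions \cite{DHPT24,Sto26}. Those works certify the moments of the data. Here the moments of the data are too large, and we search for different data whose moments can be certified.

\section{Light-Tailed Lifts}\label{sec:lifts}

After fixing notation, we proceed in three steps.
\begin{itemize}
\item[\S\ref{sec:truncate}] We truncate a sub-Gaussian vector with an explicit polynomial.
\item[\S\ref{sec:multilinear}] We iterate the truncation to lift a multilinear form in independent Gaussians.
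\item[\S\ref{sec:chaos}] We express any polynomial map as a conditional average of such forms.
\end{itemize}

\subsection{Background}

We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor. Polynomials in $w\in\R^n$ are regarded as functions on the unit sphere. There, an odd polynomial of degree at most $t$, with $t$ odd, agrees with a unique form of degree $t$. The same holds for even polynomials and even degrees.

\begin{definition}
For even polynomials $P$ and $Q$, we write $P\sle Q$ \emph{in degree $D$} if $Q-P$ agrees on the sphere with a sum of squares of forms of degree $D/2$.
\end{definition}

This implies $P\le Q$ on the sphere. Multiplying by $|w|^2$ shows that it persists in every larger even degree. Such inequalities can be added and chained, and they can be multiplied by sums of squares, in which case degrees add. In particular, $0\sle P\sle Q$ implies $P^2\sle Q^2$. They also survive expectations and conditional expectations, because the sums of squares of a given degree form a closed convex cone. All random polynomials below have coefficients with finite moments of every order.

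\begin{lemma}\label{lem:rules}
Let $u$ and $v$ be vectors of odd polynomials of degree at most $t$.
\begin{enumerate}
\item[(a)] If $h$ is a univariate polynomial that is nonnegative on $[0,\infty)$, then $h(|u|^2)\sge0$ in degree $2t\deg h$.
\item[(b)] $|u+v|^2\sle2|u|^2+2|v|^2$ in degree $2t$, and $\ip{u}{v}^2\sle|u|^2|v|^2$ in degree $4t$.
\item[(c)] If $A$ is a symmetric matrix with eigenvalues at most $b$, then $\ip{w^{\otimes r}}{Aw^{\otimes r}}\sle b$ in degree $2r$.
\item[(d)] If $u$ is random and $\E|u|^{2r}\sle T^{2r}$ in degree $D\ge2rt$, then $\E|u|^{2j}\sle T^{2j}$ in degree $D$ for all $j\le r$.
\item[(e)] If $u$ is a random scalar polynomial, $\G$ is a $\sigma$-field and $p\ge2$ is a power of two, then $\E[u\mid\G]^p\sle\E[u^p\mid\G]$ in degree $pt$.
\item[(f)] Let $M$ be a fixed matrix of odd polynomials of degree at most $t$, and let $Z$ be a standard Gaussian vector. Then $\E|MZ|^{2j}\sle(2j-1)!!\,|M|^{2j}$ in degree $2jt$.
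\end{enumerate}
\end{lemma}

\begin{proof}
For (a), write $h(s)=\sigma_0(s)+s\sigma_1(s)$, where $\sigma_0,\sigma_1$ are sums of squares and each term has degree at most $\deg h$. Part (b) follows from the parallelogram law and Lagrange's identity. For (c), factor $bI-A$ and use $|w^{\otimes r}|=1$. For (d), apply (a) to the inequality $s^j\le1-j/r+(j/r)s^r$ with $s=|u|^2/T^2$.

For (e), the difference $\E[P^2\mid\G]-\E[P\mid\G]^2$ is an average of squares, for any odd or even $P$. This gives the case $p=2$. Squaring the case $p$, and then taking $P=u^p$, gives the case $2p$.

For (f), the case $j=1$ is an equality. For $j\ge2$, Gaussian integration by parts gives
\[
\E|MZ|^{2j}=|M|^2\,\E|MZ|^{2j-2}+(2j-2)\,\E\bigl[|M^{\mathsf T}MZ|^2\,|MZ|^{2j-4}\bigr].
\]
By (b), $|M^{\mathsf T}MZ|^2\sle|M|^2|MZ|^2$. So the right side is $\sle(2j-1)|M|^2\,\E|MZ|^{2j-2}$, and we conclude by induction.
\end{proof}

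We use two classical facts about the Chebyshev polynomials $\mathsf T_q$ \cite{Che82}. First, $\mathsf T_q(\cos\phi)=\cos q\phi$. Second, any polynomial of degree at most $q$ that is bounded by $1$ on $[-1,1]$ is bounded by $(2|x|)^q$ for $|x|\ge1$.

\subsection{Truncating with a Chebyshev Polynomial}\label{sec:truncate}

Let $q\ge5$ with $q\equiv1\pmod4$, and let $R>0$. Define the odd polynomial
\[
c(r)=c_{q,R}(r)=R\,\mathsf T_q\!\left(\frac{r}{qR}\right).
\]
It imitates $R\sin(r/R)$. It is close to the identity for $|r|\ll R$, and it stays bounded by $R$ on the much longer interval $|r|\le qR$.

\begin{lemma}\label{lem:sine}
For every real $r$,
\[
|c(r)|\le R\max\left\{1,\Bigl(\frac{2|r|}{qR}\Bigr)^q\right\}
\qquad\text{and}\qquad
|c(r)-r|\le\frac{|r|^3}{R^2}+R\Bigl(\frac{2|r|}{qR}\Bigr)^q .
\]
\end{lemma}

\begin{proof}
By scaling, take $R=1$. The first bound follows from the two facts above. For $|r|>q$ it implies the second, since $|r|\le|r|^3$. For $|r|\le q$ we have $c(r)=\sin(q\arcsin(r/q))$, because $q\equiv1\pmod4$. Since $|\arcsin x-x|\le|x|^3$ on $[-1,1]$,
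\[
|c(r)-r|\le|q\arcsin(r/q)-r|+|\sin r-r|\le\frac{|r|^3}{q^2}+\frac{|r|^3}{6}\le|r|^3.\qedhere
\]
\end{proof}

Write $c(r)=r\chi(r^2)$. For a vector $u$, put $c(u)=\chi(|u|^2)\,u$. This is an odd polynomial map of degree $q$. It satisfies $|c(u)|^2=c(|u|)^2$ and $|c(u)-u|^2=(c(|u|)-|u|)^2$, and both are univariate polynomials in $|u|^2$.

The next lemma is the main step. It shows that a Gaussian substitution followed by a truncation preserves a moment bound that does not grow with the order of the moment.

\begin{lemma}\label{lem:step}
Let $p$ be a positive multiple of $4$ and let $q=p+1$. Let $M$ be a random matrix of odd polynomials of degree at most $t$, with $\E|M|^{pq}\sle T^{pq}$ in degree $D\ge pqt$. Let $Z$ be an independent standard Gaussian vector, let $u=MZ$, and let $c=c_{q,R}$ with $R\ge2T$. Then, in degree $D$,
\[
\E|c(u)|^p\sle(2R)^p\qquad\text{and}\qquad\E|c(u)-u|^2\sle\frac{40\,T^6}{R^4}.
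\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rules}(d) and (f), for $2j\le pq$ we have
\[
\E|u|^{2j}\sle(2j-1)!!\,T^{2j}\le(2j)^jT^{2j}.
\]
Lemma~\ref{lem:sine} gives two polynomial inequalities in $|u|^2$, of degrees $pq/2$ and $q$. By Lemma~\ref{lem:rules}(a), they hold in degree $D$:
\[
|c(u)|^p\sle R^p\left(1+\Bigl(\frac{4|u|^2}{q^2R^2}\Bigr)^{pq/2}\right),
\qquad
|c(u)-u|^2\sle\frac{2|u|^6}{R^4}+2R^2\Bigl(\frac{4|u|^2}{q^2R^2}\Bigr)^{q}.
\]
Taking expectations in the first gives
\[
\E|c(u)|^p\sle R^p\left(1+\Bigl(\frac{4pT^2}{qR^2}\Bigr)^{pq/2}\right)\le2R^p\le(2R)^p .
\]
For the second, note that $8T^2/(qR^2)<1$ and $q\ge5$. Hence
\[
\E|c(u)-u|^2\sle\frac{30T^6}{R^4}+2R^2\Bigl(\frac{8T^2}{qR^2}\Bigr)^{q}
\le\frac{30T^6}{R^4}+2R^2\Bigl(\frac{8T^2}{5R^2}\Bigr)^{3}\le\frac{40T^6}{R^4}.\qedhere
\]
\end{proof}

\subsection{Lifting a Multilinear Form}\label{sec:multilinear}

Let $Z_1,\dots,Z_j$ be independent standard Gaussian vectors in $\R^m$.

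\begin{lemma}\label{lem:multilinear}
Let $A:\R^n\to(\R^m)^{\otimes j}$ be linear with $|Aw|\le1$ for all unit $w$, and let
\[
V(w)=\ip{Aw}{Z_1\otimes\dots\otimes Z_j}.
\]
Let $0<\zeta\le1$ and let $p$ be a positive multiple of $4$. There is an odd $t$, depending only on $j$ and $p$, with $pt\le(p+1)^{2^j}$, and there is a random odd polynomial $W$ of degree at most $t$ such that, in degree $pt$,
\[
\E\,W^p\sle\Bigl((36/\zeta)^{(3/2)^j}\Bigr)^p\qquad\text{and}\qquad\E\,(W-V)^2\sle2^j\zeta^2 .
\]
\end{lemma}

\begin{proof}
The orders of the moments are chosen backwards, and the scales are chosen forwards. Put
\[
p_j=p,\quad p_{i-1}=p_i(p_i+1),\qquad\quad T_0=1,\quad R_i=\frac{3T_{i-1}^{3/2}}{\sqrt\zeta},\quad T_i=2R_i .
\]
Each $p_i$ is a multiple of $4$. Since $p_{i-1}+1\le(p_i+1)^2$, we have $p_0\le(p+1)^{2^j}$. Also $T_i=(36/\zeta)^{(3/2)^i-1}$ and $R_i\ge2T_{i-1}$.

Let $V_0=W_0=Aw$. For $i=1,\dots,j$ define
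\[
V_i=V_{i-1}Z_i,\qquad W_i=c_{p_i+1,\,R_i}(W_{i-1}Z_i).
\]
Here a tensor of order $j-i+1$ is viewed as a matrix whose columns are indexed by its first index. Thus $V_j=V$. The entries of $W_i$ are odd polynomials in $w$ of degree at most $t_i=\prod_{h\le i}(p_h+1)$, and $t_ip_i=p_0$ for every $i$.

We show by induction that, in degree $p_0$,
\[
\E|W_i|^{p_i}\sle T_i^{p_i}\qquad\text{and}\qquad\E|W_i-V_i|^2\sle(2^i-1)\zeta^2 .
\]
For $i=0$, Lemma~\ref{lem:rules}(c) gives $|Aw|^2\sle1$. Multiplying by $1+|Aw|^2+\dots+|Aw|^{p_0-2}$ gives $|Aw|^{p_0}\sle1$.

For $i\ge1$, apply Lemma~\ref{lem:step} to $M=W_{i-1}$, which is independent of $Z_i$. This gives the moment bound. It also gives
\[
\E|W_i-W_{i-1}Z_i|^2\sle\frac{40\,T_{i-1}^6}{R_i^4}\le\frac{\zeta^2}{2}.
\]
Since $\E|(W_{i-1}-V_{i-1})Z_i|^2=\E|W_{i-1}-V_{i-1}|^2$, Lemma~\ref{lem:rules}(b) yields
\[
\E|W_i-V_i|^2\sle2\,\E|W_{i-1}-V_{i-1}|^2+\zeta^2 .
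\]
This completes the induction. Take $W=W_j$ and $t=t_j$.
\end{proof}

\subsection{Extending the Lift to Polynomial Maps}\label{sec:chaos}

We state the result for conditional expectations of polynomial maps. This costs nothing, and it will let us treat random bits.

\begin{theorem}\label{thm:lift}
Let $P:\R^m\to\R^n$ be a polynomial map of degree at most $d$, with $\E P(G)=0$ and $\E\ip{w}{P(G)}^2\le K^2$ for all unit $w$. Let $Y=\E[P(G)\mid\G]$ for a $\sigma$-field $\G\subseteq\sigma(G)$, and let $0<\eta\le K$. There is a number
\[
T=T(d,K,\eta)\le K\,(2K/\eta)^{2^{O(d)}}
\]
with the following property. For every power of two $p\ge4$ there is an odd $t=t(d,p)$ with $pt\le(p+1)^{2^d}$, and a $\G$-measurable random form $\ell$ of degree $t$, such that in degree $pt$
\[
\E\,\ell(w)^p\sle T^p\qquad\text{and}\qquad\E\,(\ell(w)-\ip{w}{Y})^2\sle\eta^2 .
\]
\end{theorem}

\begin{proof}
Let $H_j(G)$ be the Hermite tensor of order $j$, so that $\ip{a^{\otimes j}}{H_j(G)}=\mathrm{He}_j(\ip{a}{G})$ for unit $a$. Expand
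\[
\ip{w}{P(G)}=\sum_{j=1}^d\ip{A_jw}{H_j(G)},
\]
where $A_j$ is linear and takes values in symmetric tensors. By orthogonality, $j!\,|A_jw|^2\le K^2$ for unit $w$.

For each $j$, enlarge the probability space to carry independent standard Gaussian vectors $Z_1,\dots,Z_j$ with $G=(Z_1+\dots+Z_j)/\sqrt j$. Then every symmetric tensor $S$ satisfies
\begin{equation}\label{eq:decouple}
\E\bigl[\ip{S}{Z_1\otimes\dots\otimes Z_j}\bigm|G\bigr]=j^{-j/2}\ip{S}{H_j(G)}.
\end{equation}
It suffices to check this for $S=a^{\otimes j}$ with $|a|=1$. For that, put $\sigma=(s_1+\dots+s_j)/\sqrt j$ and compare the coefficients of $s_1\cdots s_j$ in
\[
\E\Bigl[\exp\sum_i\bigl(s_i\ip{a}{Z_i}-s_i^2/2\bigr)\Bigm|G\Bigr]=\exp\bigl(\sigma\ip{a}{G}-\sigma^2/2\bigr).
\]

Let $V^{(j)}=j^{j/2}\ip{A_jw}{Z_1\otimes\dots\otimes Z_j}$. Since $j^j/j!\le e^j$, we have $|j^{j/2}A_jw|\le K_1:=e^{d/2}K$. Apply Lemma~\ref{lem:multilinear} to $V^{(j)}/K_1$ with $\zeta=\eta/(d\,2^{d/2}K_1)$, and scale back. We obtain polynomials $W^{(j)}$ with
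\[
\E\,(W^{(j)})^p\sle(T/d)^p,\qquad\E\,(W^{(j)}-V^{(j)})^2\sle(\eta/d)^2,
\]
where $T=dK_1(36/\zeta)^{(3/2)^d}$. The degrees increase with $j$, so we may use the value of $t$ for $j=d$ throughout.

Let $J$ be uniform on $\{1,\dots,d\}$ and independent of everything else. By \eqref{eq:decouple}, $\ip{w}{Y}=\E[d\,V^{(J)}\mid\G]$. Define $\ell=\E[d\,W^{(J)}\mid\G]$. Both conclusions now follow from Lemma~\ref{lem:rules}(e).
\end{proof}

\section{Agnostically Learning Halfspaces}\label{sec:learning}

We analyze the learner under one hypothesis that covers both of our main theorems.

\begin{definition}
A random vector $X$ is \emph{$(d,K,\eta)$-decomposable} if it has the law of $\mu_0+Y+E$, where $\mu_0$ is a fixed vector, $Y$ is as in Theorem~\ref{thm:lift}, and $\E\ip{w}{E}^2\le\eta^2$ for all unit $w$. The vectors $Y$ and $E$ may be dependent.
\end{definition}

\begin{proposition}\label{prop:learn}
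Let $K\ge\gamma>0$, $\eta=\gamma\eps/k$ and $\Lambda=K/\eta$. There is a randomized learner that, whenever the marginal of $\D$ is $(d,K,\eta)$-decomposable, outputs a hypothesis with expected error at most $\opt_\gamma+9\eps$. Training the hypothesis and evaluating it both take time $n^{C}$, where $C=\Lambda^{2^{O(d)}}$.
\end{proposition}

The parameters are chosen in the following order.
\begin{enumerate}
\item $T=T(d,K,\eta)$ is given by Theorem~\ref{thm:lift}.
\item $a=k\lceil C_0kT/(\gamma\eps)\rceil$, where $C_0$ is an absolute constant from Jackson's theorem.
\item $p$ is the least power of two that is at least $4$ and at least $a+\log_2(3k/\eps)$.
\item $t=t(d,2p)$ is given by Theorem~\ref{thm:lift}, and $D=2pt$.
\end{enumerate}
There is no circularity, because $T$ does not depend on $p$. Since $\Lambda\ge k/\eps\ge2$, each of $T/\eta,a,p,t,D$ is at most $\Lambda^{2^{O(d)}}$. The sample size $N$ is an even number, and $N=n^{\Lambda^{2^{O(d)}}}$ will suffice for every requirement below. We write $\avg_i$ for the average over $i=1,\dots,N$.

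\subsection{The Semidefinite Program}

The input is a list of unlabeled points $x_1,\dots,x_N$. The unknowns are a center $\mu\in\R^n$, corrections $o_i\in\R^n$, and forms $\ell_i$ of degree $t$.

\begin{center}The Lifting Program (inequalities $\sle$ in degree $D$)\end{center}
\vspace{-1em}
\begin{align}
\avg_i\ \ell_i(w)^p&\sle(2T)^p,\label{eq:P1}\\
\avg_i\ \bigl(\ell_i(w)-\ip{w}{x_i-\mu-o_i}\bigr)^2&\sle9\eta^2,\label{eq:P2}\\
\avg_i\ |o_i|&\le\eta.\label{eq:P3}
\end{align}

This is a semidefinite program of size $\mathrm{poly}(N,n^D)$. To see this, let $z$ be the vector of monomials of degree $r$, and let $u=\ip{b}{z}$ be a form. Then $S\sge u^2$ in degree $2r$ exactly when $S=\ip{z}{Az}$ for some matrix $A\succeq bb^{\mathsf T}$. By the Schur complement, this is a linear matrix inequality in $(A,b)$. For \eqref{eq:P1}, introduce forms $S_{i,1},\dots,S_{i,\log_2p}$ and require
\[
S_{i,1}\sge\ell_i^2,\qquad S_{i,h+1}\sge S_{i,h}^2,\qquad\avg_i S_{i,\log_2p}\sle(2T)^p .
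\]
These constraints imply \eqref{eq:P1} by repeated squaring. Conversely, if \eqref{eq:P1} holds we may take $S_{i,h}=\ell_i^{2^h}$. Constraint \eqref{eq:P2} is handled in the same way with one square, and \eqref{eq:P3} is a second-order cone constraint.\footnote{We treat linear and semidefinite programs as solved exactly, but nothing depends on this. The constraints bound all the unknowns, including the Gram matrices, in terms of the input. Enlarging the right-hand sides by a constant factor makes the program strictly feasible, with an inverse-exponential margin, so the ellipsoid method applies \cite{GLS88}. Only the constants in \eqref{eq:sound} change.}

The only consequence of the constraints that we use is that, for every unit $w$,
\begin{equation}\label{eq:sound}
\avg_i\ \ell_i(w)^p\le(2T)^p\qquad\text{and}\qquad\avg_i\ \bigl|\ell_i(w)-\ip{w}{x_i-\mu}\bigr|\le4\eta .
\end{equation}

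\subsection{Feasibility}

We first check that certificates pass from a distribution to a sample.

\begin{lemma}\label{lem:sample}
Let $u$ be a random form of degree $t$, let $j$ be even, and suppose that $\E\,u(w)^{2j}\le b^{2j}$ for all unit $w$. Let $u_1,\dots,u_N$ be independent copies of $u$, and let $\tau>0$. Then $\avg_iu_i^j\sle\E u^j+\tau$ in degree $tj$, except with probability at most $(n+2t)^{tj}b^{2j}/(N\tau^2)$.
\end{lemma}

\begin{proof}
Write $u(w)=\ip{U}{w^{\otimes t}}$ with $U$ symmetric. Let $g$ be a standard Gaussian vector in $\R^n$, and let $\omega$ be uniform on the sphere. The top Hermite component of $u(g)$ has squared norm $t!\,|U|^2$. Hence
\[
|U|^2\le\E_g\,u(g)^2=\E|g|^{2t}\cdot\E_\omega\,u(\omega)^2\le(n+2t)^t\,\E_\omega\,u(\omega)^2 .
\]
By Jensen's inequality, $\E|U|^{2j}\le(n+2t)^{tj}b^{2j}$.

The tensor $\Delta=\avg_iU_i^{\otimes j}-\E U^{\otimes j}$ has $\E|\Delta|^2\le\E|U|^{2j}/N$. So $|\Delta|\le\tau$, except with the stated probability. In that case, view $\Delta$ as a square matrix and symmetrize it. Its eigenvalues are at most $\tau$, and Lemma~\ref{lem:rules}(c) gives $\ip{\Delta}{w^{\otimes tj}}\sle\tau$.
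\end{proof}

\begin{lemma}\label{lem:feasible}
If $x_1,\dots,x_N$ are independent copies of a $(d,K,\eta)$-decomposable vector, then the program is feasible with probability at least $1-3\eps$.
\end{lemma}

\begin{proof}
Let $\ell$ be the lift of $Y$ given by Theorem~\ref{thm:lift} for the exponent $2p$. Split $E=E'+o$, where $o=E$ if $|E|>n\eta/\eps$ and $o=0$ otherwise. Realize the sample as $x_i=\mu_0+Y_i+E_i'+o_i$, using independent copies of $(Y,E',o,\ell)$. We show that $\mu_0$, the $o_i$ and the $\ell_i$ satisfy each constraint with probability at least $1-\eps$.

For \eqref{eq:P3}, we have $\E|o|\le\E|E|^2\cdot\eps/(n\eta)\le\eps\eta$. Apply Markov's inequality.

For \eqref{eq:P1}, Lemma~\ref{lem:rules}(d) gives $\E\ell^p\sle T^p$. Apply Lemma~\ref{lem:sample} with $j=p$, $b=T$ and $\tau=T^p$.

For \eqref{eq:P2}, let $u=\ell(w)-\ip{w}{Y+E'}$, written as a form of degree $t$. By Lemma~\ref{lem:rules}(b) and (c),
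\[
\E u^2\sle2\,\E(\ell-\ip{w}{Y})^2+2\,\E\ip{w}{E'}^2\sle4\eta^2 .
\]
A Gaussian polynomial of degree at most $d$ has $L_4$ norm at most $3^{d/2}$ times its $L_2$ norm \cite{OD14}, and conditioning does not increase the $L_4$ norm. So $u(w)$ has $L_4$ norm at most $b=T+3^{d/2}K+n\eta/\eps$ for every unit $w$. Apply Lemma~\ref{lem:sample} with $j=2$ and $\tau=5\eta^2$.
\end{proof}

The latent variables appear only in this proof. The solver may return an entirely different solution, and the next step works with any solution.

\subsection{Regression on the Lift}

Given a solution, let $\psi_i$ be the vector of all monomials of degree at most $a$ in the coefficients of $\ell_i$. Its dimension is $M\le(n^t+1)^a$.

\begin{lemma}\label{lem:approx}
Suppose \eqref{eq:sound} holds, and let $y_1,\dots,y_N\in\{\pm1\}$ be any labels. If $f\in\C_k$ makes a $\gamma$-mistake on a fraction $\beta$ of the pairs $(x_i,y_i)$, then there is $v\in\R^M$ with
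\[
\avg_i\ |\ip{v}{\psi_i}-y_i|\le2\beta+6\eps .
\]
\end{lemma}

\begin{proof}
Let $f$ be given by $B$, $w_j$ and $\theta_j$. Extend $B$ multilinearly to $[-1,1]^k$. For $z\in\R^k$, let $\phi(z)$ be the value of this extension at the point whose $j$-th coordinate is $(z_j+\ip{w_j}{\mu}-\theta_j)/\gamma$, clipped to $[-1,1]$. Then $|\phi|\le1$, and $\phi$ is $(1/\gamma)$-Lipschitz in each coordinate. At the point $(\ip{w_j}{x_i-\mu})_{j\le k}$ it equals $y_i$, unless $f$ makes a $\gamma$-mistake on $(x_i,y_i)$. Put $z^{(i)}=(\ell_i(w_j))_{j\le k}$. By \eqref{eq:sound},
\[
\avg_i\ |\phi(z^{(i)})-y_i|\le2\beta+4k\eta/\gamma=2\beta+4\eps .
\]

Jackson's theorem \cite{Che82} approximates a $1$-Lipschitz function on $[-1,1]$ within $O(1/r)$ by a polynomial of degree $r$, using a linear operator that does not increase the uniform norm. Apply it in each coordinate, with $r=a/k$. For a suitable $C_0$, this gives a polynomial $Q$ of total degree at most $a$ with $|Q-\phi|\le\eps$ on the cube $[-4T,4T]^k$.

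Now let $z$ lie outside the cube, so that $\rho=\|z\|_\infty/(2T)>2$. Restrict $Q$ to the line through $0$ and $z$. Since $|Q|\le2$ on the cube, the Chebyshev growth bound gives $|Q(z)|\le2\rho^a$. Therefore $|Q(z)-\phi(z)|\le3\rho^a\le3\cdot2^{a-p}\rho^p$. For every $z$, we conclude that
\[
|Q(z)-\phi(z)|\le\eps+3\cdot2^{a-p}\sum_{j=1}^k\Bigl(\frac{z_j}{2T}\Bigr)^p .
\]
By \eqref{eq:sound} and the choice of $p$, the average of the right side over the points $z^{(i)}$ is at most $2\eps$.

Finally, each $\ell_i(w_j)$ is a linear function of the coefficients of $\ell_i$, and this function does not depend on $i$. Hence $Q(z^{(i)})=\ip{v}{\psi_i}$ for a single vector $v$.
\end{proof}

\subsection{From the Sample to a Hypothesis}

The program assigns features only to the points it is given. So the hypothesis includes the query point in the program. It stores $N/2$ labeled examples, $N/2-1$ further unlabeled examples, and a uniformly random permutation of $\{1,\dots,N\}$. On a query $x$ it does the following.
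\begin{enumerate}
\item Add $x$ to the stored points, order them by the permutation, and solve the lifting program. If it is infeasible, answer $1$.
\item Find $v$ minimizing $\sum_i|\ip{v}{\psi_i}-y_i|$ over the labeled points, by linear programming.
\item Choose $s\in[-1,1]$ minimizing the number of labeled points with $\sgn(\ip{v}{\psi_i}-s)\ne y_i$.
\item Answer $\sgn(\ip{v}{\psi}-s)$, where $\psi$ is the feature vector assigned to $x$.
\end{enumerate}
Steps 2--4 are the $L_1$ regression algorithm of \cite{KKMS08}.

\begin{proof}[Proof of Proposition~\ref{prop:learn}]
The running time is $\mathrm{poly}(N,n^D,M)$. Because of the permutation, the expected error is the error probability of the following experiment. Draw $N$ labeled examples and solve the program on their points. Then choose a uniformly random half as the training set, and a uniformly random query from the other half.

Fix in advance $f\in\C_k$ whose probability of a $\gamma$-mistake is at most $\opt_\gamma+\eps$. Condition on the $N$ examples and on a solution of the program. Only the split remains random. Let $\beta$ be the fraction of the examples on which $f$ makes a $\gamma$-mistake.

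The vector of Lemma~\ref{lem:approx} does not depend on the split. So the optimal average loss in Step 2 has expectation at most $2\beta+6\eps$. For $s$ uniform in $[-1,1]$, any real $r$ and any $y\in\{\pm1\}$, we have $\P[\sgn(r-s)\ne y]\le|r-y|/2$. Hence the expected training error after Step 3 is at most $\beta+3\eps$.

The vector $\psi_i$ includes the constant monomial, so by Sauer's lemma Step 4 can label the $N$ points in at most $(N+1)^M$ ways. For a fixed labeling, Hoeffding's inequality for sampling without replacement \cite{Hoe63} shows that the errors on the two halves differ by more than $\eps$ with probability at most $2e^{-N\eps^2/4}$. Our choice of $N$ makes $2(N+1)^Me^{-N\eps^2/4}\le\eps$. Thus the expected error on the query is at most $\beta+5\eps$.

Now average over the examples. We have $\E\beta\le\opt_\gamma+\eps$, and by Lemma~\ref{lem:feasible} infeasibility contributes at most $3\eps$.
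\end{proof}

The usual repetition turns a bound on the expectation into a bound with high probability. If the expected error is at most $\alpha$, then by Markov's inequality one run has error at most $\alpha+\eps$ with probability at least $\eps$. We make $O(\eps^{-1}\log(1/\delta))$ independent runs and keep the hypothesis that does best on a fresh sample. With probability $1-\delta$, its error is at most $\alpha+2\eps$. It therefore suffices to prove our theorems with expected excess error $O(\eps)$, and then rescale $\eps$.

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\eta=\gamma\eps/k$ and $d=\lceil L^2/\eta^2\rceil$. Write $F=\sum_{j\ge0}F_j$ for the Hermite or Fourier expansion of $F$ by degree. In both cases, Definition~\ref{def:generated} says that
\[
\sum_{j\ge1}j\,\E\ip{w}{F_j}^2\le L^2\qquad\text{for all unit }w.
\]
Take $\mu_0=F_0$, $Y=F_1+\dots+F_d$ and $E=\sum_{j>d}F_j$. Then $\E\ip{w}{E}^2\le L^2/d\le\eta^2$.

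In the Gaussian case, $Y$ is a polynomial map of the kind required, with $K=L$. In the Boolean case, realize the bits as $\sgn(G_i)$ and let $\G$ be the $\sigma$-field they generate. Since $\E[G_i\mid\G]=\sqrt{2/\pi}\,\sgn(G_i)$, we have $Y=\E[P(G)\mid\G]$ for
\[
P(G)=\sum_{1\le|S|\le d}(\pi/2)^{|S|/2}\,\widehat F(S)\prod_{i\in S}G_i .
\]
So in either case the marginal is $(d,K,\eta)$-decomposable with $K=(\pi/2)^{d/2}L$. Apply Proposition~\ref{prop:learn}. Here $\Lambda=2^{O(d)}$, so the exponent is $\exp\exp O(d)$.

The last assertion of the theorem follows from a union bound over the $k$ slabs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $X=P(G)$ have covariance $\Sigma$. We first normalize $\Sigma$. Let $\widehat\Sigma$ be the average of $(X-\tilde X)(X-\tilde X)^{\mathsf T}/2$ over $N_0=\lceil4\cdot9^dn^2/\eps\rceil$ independent pairs of samples. Its range lies in that of $\Sigma$ almost surely, and we take all inverses on that range. By the $L_4$ bound for Gaussian polynomials,
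\[
\E\,\bigl|\Sigma^{-1/2}\widehat\Sigma\,\Sigma^{-1/2}-I\bigr|^2\le9^dn^2/N_0 .
\]
So with probability at least $1-\eps$ we have $\Sigma/2\preceq\widehat\Sigma\preceq3\Sigma/2$. Assume this holds.

Let $X'=\widehat\Sigma^{-1/2}X$, where the matrix acts as zero on the kernel of $\Sigma$. Then $X'$ is again a Gaussian polynomial vector of degree at most $d$. Its covariance is at most $2I$, so it is $(d,\sqrt2,\eta)$-decomposable for every $\eta$, with $E=0$.

The component of $X$ in the kernel of $\Sigma$ is almost surely constant. Hence each halfspace of $X$ is almost surely constant, or agrees almost surely with a halfspace $\sgn(\ip{w}{X'}-\theta)$ whose unit normal lies in the range of $\Sigma$. Constant halfspaces can be absorbed into $B$.\footnote{If $\Sigma=0$, the marginal is a point mass and the learner outputs the majority label.} In the other case, $\ip{w}{X'}$ has variance at least $2/3$.

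The Carbery--Wright inequality \cite{CW01} states that every nonzero polynomial $h$ of degree at most $d$ satisfies $\P[|h(G)|\le\alpha\|h\|_2]\le C_1d\,\alpha^{1/d}$, where $C_1\ge1$ is an absolute constant. With $\gamma=\frac12(\eps/C_1dk)^d$, it gives
\[
\P\bigl[|\ip{w}{X'}-\theta|\le\gamma\bigr]\le\eps/k .
\]
So $\opt_\gamma$ for $X'$ is at most $\opt+\eps$. Proposition~\ref{prop:learn}, applied to $X'$, gives overall expected error at most $\opt+11\eps$. Here $\Lambda=(2dk/\eps)^{O(d)}$, so the exponent is $(2k/\eps)^{2^{O(d)}}$.
\end{proof}

Corollary~\ref{cor:copula} is deduced from Theorem~\ref{thm:general} in the appendix.

\section{Further Work}\label{sec:further}

Is anti-concentration enough by itself? We do not know whether halfspaces are efficiently learnable under every distribution with bounded covariance and bounded one-dimensional densities. Our proof uses the generating map only in Lemma~\ref{lem:feasible}. The algorithm therefore succeeds under any distribution for which the lifting program is usually feasible, and this can be tested from unlabeled samples. It would be interesting to characterize these distributions. Polynomial images of general log-concave vectors are a natural next case.

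What is the right exponent? Some growth with $d$ is unavoidable for statistical query algorithms. Agnostically learning degree-$d$ threshold functions of $m$ Gaussians has statistical query complexity $m^{\Omega(d^2/\eps^2)}$ \cite{DKPZ21}. These functions are halfspaces in $n=m^{O(d)}$ dimensions, which gives a lower bound of $n^{\Omega(d/\eps^2)}$ in the setting of Theorem~\ref{thm:poly}. Our exponent is doubly exponential in $d$, because each truncation squares the order of the moment that the previous one must control. Can it be made polynomial in $d/\eps$?

\appendix
\section{Correlated Heavy-Tailed Coordinates}

\begin{proof}[Proof of Corollary~\ref{cor:copula}]
The hypotheses of Theorem~\ref{thm:general} are invariant under rotation, so we may check them with $U=I$. Write $Y=\Sigma^{1/2}G$ and $X=(\varphi(Y_i))_{i\le n}$. For unit $w$,
\[
\E\,|\nabla\ip{w}{X}|^2=\E\,\bigl|\Sigma^{1/2}(w_i\varphi'(Y_i))_{i\le n}\bigr|^2\le\kappa\,\E\,\varphi'(G_1)^2 .
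\]
So $X$ is $L$-generated, with $L$ depending only on $\varphi$ and $\kappa$.

It remains to bound the probability of a slab. Write $Y=Y^0+\xi/\sqrt\kappa$, where $\xi$ is a standard Gaussian vector and $Y^0$ is an independent Gaussian vector with covariance $\Sigma-I/\kappa$. Fix $\rho\ge1$, and call $i$ \emph{good} if $|Y_i^0|\le\rho$ and $|\xi_i|\le\rho$. By Markov's inequality, the good indices satisfy $\sum w_i^2\ge1/2$, except with probability at most $4\,\P[|G_1|>\rho]$.

Condition on $Y^0$, on the set of good indices, and on $\xi_i$ for all other indices. The variables $\varphi(Y_i)$ with $i$ good are then independent. Their densities are at most
\[
b=\sqrt\kappa\Big/\min_{|s|\le2\rho}\varphi'(s).
\]
By \cite[Theorem 1.2]{RV15}, a linear combination of such variables whose coefficient vector has length one has density at most $\sqrt2\,b$. Therefore
\[
\P\bigl[|\ip{w}{X}-\theta|\le\gamma\bigr]\le4\,\P[|G_1|>\rho]+4b\gamma .
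\]
Choose $\rho$, and then $\gamma\le L$, so that the right side is at most $\eps/k$. Now apply Theorem~\ref{thm:general}.
\end{proof}

Finally, we check the examples. For the log-normal law, $\varphi(s)=e^s$. For the other two, let $\varphi$ be the increasing map that sends the Gaussian to the given law. In both cases the density is continuous and positive, and the smaller of the two tail probabilities at $x$ is $O(1+|x|)$ times the density at $x$. Together with the Gaussian Mills ratio, this gives
\[
\varphi'(s)=O\bigl((1+|s|)(1+|\varphi(s)|)\bigr).
\]
Both laws have a finite moment of some order greater than two. So $\varphi'(G_1)$ is square-integrable, by H\"older's inequality.

\end{document}
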